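# Conical singularities of optimal composite membranes in three and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The composite membrane problem asks for the arrangement of two materials of given volumes that minimizes the first Dirichlet eigenvalue. In the plane the optimal interface is known to be analytic. We prove that this fails in every dimension $n\ge3$ and at every contrast: the unique optimal interface can have a conical point, where the eigenfunction is not $C^{1,1}$. At low contrast this happens, for a suitable volume, in a generic non-contractible domain. The singular set can have dimension $n-3$, but its $(n-2)$-dimensional measure is always zero. The proofs use a local expansion of the field and the logarithmic term generated by a piecewise constant source in a cone.

## 1. Introduction

Suppose that a body of prescribed shape and mass is to be built from two materials of different densities so that its fundamental frequency is as low as possible. This design problem was studied by Cox and McLaughlin [10] and by Chanillo, Grieser, Imai, Kurata and Ohnishi [6]. Optimal designs exist, and the heavy material occupies a superlevel set of the eigenfunction. The interface is analytic wherever the gradient of the eigenfunction does not vanish [7]. The question of its regularity at the remaining points goes back to [6].

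In two dimensions the answer is known. After work of Shahgholian [16] and of Chanillo and Kenig [8], Chanillo, Kenig and To [9] proved that the gradient never vanishes on an optimal interface. To our knowledge, it has remained open whether their theorem extends to $n\ge3$.

The local model is the unstable obstacle problem $-\Delta v=\chi_{\{v>0\}}$. Monneau and Weiss [15] bounded the dimension of the singular set of its energy minimizers by $n-2$, and excluded singular points of planar minimizers by a second variation argument. Singular *solutions* were constructed by Andersson and Weiss [4] in the plane and by Andersson, Shahgholian and Weiss [2] in $\mathbb R^3$; their structure is analysed in [1, 2, 3]. The planar singular solutions do not minimize the energy, so the existence of singular solutions does not decide the question for minimizers.

In this paper we answer the question in the negative. The result has two main features. i) The singular configurations are unique global minimizers. ii) No symmetry is needed: at low contrast they arise from saddle points of the first eigenfunction of the homogeneous body. We also prove that the singular set of every optimal design is $\mathcal H^{n-2}$-null. Thus edges never occur, although conical points do. For $n=2$ this recovers the theorem of [9].

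The method resembles the corner analysis used by Xiang and Hu [18], following Elschner and Hu [11], to identify binary gratings. They treat the same transmission problem as we do. They isolate the leading polynomial of the field at a corner, and study the logarithmic term produced by a Poisson equation with a piecewise defined source in adjacent sectors. Their Cauchy data force the coefficient of that term to vanish. Here it does not vanish, and we use its sign along each principal axis to keep a saddle nondegenerate at all scales. Hardy's inequality then turns nondegeneracy into global minimality.

Several ideas are borrowed. Following a quadratic polynomial through the scales, and proving that it grows logarithmically, is the method of [1, 2, 3], which contain related sign computations for harmonic polynomials. Placing the interface at a critical level by a fixed point argument comes from [4]. The proof of the measure estimate is a capacitary version of the arguments in [9, 15]. The use of Hardy's inequality for the stability of singular solutions is familiar from [5].

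Section 2 states the results and Section 3 contains the lemmas. Sections 4 and 5 construct singular minimizers, and Section 6 estimates the singular set. An appendix shows that our hypothesis on the domain is generic, and Section 8 lists what remains open.

## 2. Mathematical formulation and main results

Let $\Omega\subset\mathbb R^n$ be a bounded connected Lipschitz domain, and let $\varepsilon>0$ be the contrast. For measurable $D\subset\Omega$ put $\rho_D=1+\varepsilon\chi_D$ and
$$
\lambda(D)=\min_{0\ne w\in H_0^1(\Omega)}\frac{\int_\Omega|\nabla w|^2}{\int_\Omega\rho_Dw^2}.
$$
Given $0<A<|\Omega|$, a set $D$ is *optimal* if it minimizes $\lambda(D)$ subject to $|D|=A$. Sets that differ by a null set are identified.

By [6, 10], an optimal set has the form $D=\{u>t\}$, where $t>0$ and $u>0$ is its eigenfunction:
$$
-\Delta u=\lambda\,(1+\varepsilon\chi_{\{u>t\}})\,u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega. \tag{2.1}
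$$
Here $u\in C(\overline\Omega)\cap W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$. The Laplacian of such a function vanishes almost everywhere on each level set, so $|\{u=t\}|=0$. The *singular set* is the compact set
$$
S=\{x\in\Omega:\ u(x)=t,\ \nabla u(x)=0\}.
$$

Let $u_0>0$ be the first Dirichlet eigenfunction of $-\Delta$ in $\Omega$. We use the following hypothesis.

**(H)** The function $u_0$ has a critical point $x_0$ with invertible and indefinite Hessian, and no other critical point lies on $\{u_0=u_0(x_0)\}$.

It holds for an open dense set of smooth non-contractible domains; see the appendix.

**Theorem 2.1.** *Let $n\ge3$ and assume (H). For every sufficiently small $\varepsilon>0$ there is a volume $A$ for which the following hold.*

*(i) The optimal set $D$ is unique.*

*(ii) The singular set consists of one point $\xi\in\partial D$, and $D$ is not a Lipschitz domain near $\xi$.*

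*(iii) There are invertible indefinite symmetric matrices $Q(r)$, with $|Q(r)|$ comparable to $\ln(1/r)$ as $r\to0$, such that*
$$
u(\xi+x)=t+\tfrac12\,x\cdot Q(r)x+O(r^2)\qquad\text{for }|x|\le r.
$$
*In particular, $u$ is not $C^{1,1}$ near $\xi$.*

**Theorem 2.2.** *Let $n\ge3$.*

*(a) For every $\varepsilon>0$ there are a $C^2$ domain and a volume for which (i)–(iii) hold.*

*(b) If $n\ge4$, there are a smooth domain, a contrast and a volume for which the optimal set is unique and $S$ is a sphere of dimension $n-3$.*

*(c) There is a function $v$ on a ball which is the unique minimizer of $\int(|\nabla v|^2-2v_+)$ for its boundary values and is not $C^{1,1}$ near the centre.*

**Theorem 2.3.** *For every $n\ge2$, every $\Omega,\varepsilon,A$ and every optimal set, $\mathcal H^{n-2}(S)=0$.*

## 3. Preliminary lemmas

For a symmetric matrix $Q$, let $|Q|$ be its Frobenius norm, $Q^\circ$ its traceless part, and $P_Q(x)=\frac12x\cdot Qx$. Constants written $C_n$ or $c_n$ depend only on $n$.

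Let $\eta(x)=c_n\exp(-1/(1-|x|^2))$ be the standard mollifier on $B_1$, with radial derivative $\eta'$. For $0<r\le1$ and measurable $E$ define
$$
v_r(x)=\frac{v(rx)}{r^2},\qquad Q_v(r)=\int(\nabla^2v)(rx)\,\eta(x)\,dx,
$$
$$
K_{ij}(x)=-\partial_i(x_j\eta(x)),\qquad \mathcal K(E)=\int_EK(x)\,dx.
$$
Note that $\mathcal K(\mathbb R^n)=0$.

**Lemma 3.1.** *Suppose that $v(0)=0$, $\nabla v(0)=0$ and $|v|+|\Delta v|\le N$ in $B_2$. Then, for $r=e^{-s}\le1$,*
$$
\|v_r-P_{Q_v(r)}\|_{C^1(\overline{B_1})}\le C_nN, \tag{3.1}
$$
$$
\frac{d}{ds}Q_v(e^{-s})=-\int(\Delta v)(rx)\,K(x)\,dx. \tag{3.2}
$$

*Proof.* Write $v=\Gamma*f+h$, where $\Gamma$ is the fundamental solution of $\Delta$, $f=\chi_{B_2}\Delta v$, and $h$ is harmonic with $|h|\le C_nN$. Put
$$
T_r=\nabla^2h(0)+\int_{|y|>2r}\nabla^2\Gamma(-y)f(y)\,dy .
$$
Split the potential at $|y|=2r$ and apply Taylor's formula to the outer part and to $h$. For $|x|\le r$ this gives
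$$
|\nabla v(x)-T_rx|\le C_nN\Big(r^2+\int_{|y|<3r}|y|^{1-n}dy+r^2\int_{|y|>2r}|y|^{-n-1}dy\Big)\le C_nNr.
$$
Hence $Q_v(r)-T_r=-\int(\nabla v_r-T_rx)\otimes\nabla\eta$ is bounded by $C_nN$, and (3.1) follows.

Next let $\eta_r(x)=r^{-n}\eta(x/r)$, so that $Q_v(r)=\int v\,\nabla^2\eta_r$ and $\partial_s\eta_r=\operatorname{div}(x\eta_r)$. The field $x\eta_r$ is a gradient, so $\partial_j\operatorname{div}(x\eta_r)=\Delta(x_j\eta_r)$. Integration by parts gives (3.2). ∎

If $-\Delta v=\chi_E$ for a cone $E$, then (3.2) reads $Q_v(r)=Q_v(1)+\mathcal K(E)\ln(1/r)$. Thus $\mathcal K(E)$ is the coefficient of the logarithmic corner term. The next two lemmas determine its sign when $E$ is close to a quadratic cone. It is essential that the first needs no upper bound on $|Q|$.

**Lemma 3.2.** *There is $\delta_n>0$ with the following property. Let $Q$ be indefinite, with all eigenvalues of modulus at least $\kappa>0$. Let $e$ be a unit eigenvector whose eigenvalue $p$ satisfies $|p|\le2\kappa$. If $E$ agrees with $\{P_Q>0\}$ on $B_1\cap\{|P_Q|>\delta_n\kappa\}$, then*
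$$
p\;e\cdot\mathcal K(E)e\ge0 .
$$

*Proof.* We may take $\kappa=1$ and $\delta_n\le1$. Replacing $(Q,E)$ by $(-Q,\mathbb R^n\setminus E)$ if necessary, assume $1\le p\le2$. In principal axes, with $e=e_1$ and $x'=(x_2,x'')$,
$$
P_Q=\tfrac p2x_1^2+R(x'),\qquad R(x')=R_0(x'')-\tfrac q2x_2^2,\qquad q\ge1 .
$$
Let $m$ be the $(n-1)$-dimensional measure of $\{|x'|<1,\ |R|\le2\}$. On $B_1\cap\{|P_Q|\le\delta_n\}$ we have $|R|\le2$, and each line parallel to $e_1$ meets this set in length at most $4\sqrt{\delta_n}$. Hence
$$
|\mathcal K_{11}(E)-\mathcal K_{11}(\{P_Q>0\})|\le C_n\sqrt{\delta_n}\,m. \tag{3.3}
$$
Integration in $x_1$ gives
$$
\mathcal K_{11}(\{P_Q>0\})=\int_{\{R<0\}}2y\,\eta(y,x')\,dx',\qquad y=\sqrt{-2R(x')/p}. \tag{3.4}
$$
It suffices to bound (3.4) below by $c_nm$.

Let $\theta=1/10$. By homogeneity, $Z=\{|x'|<\theta,\ |R|\le2\theta^2\}$ has measure $\theta^{n-1}m$. Let $Z'$ consist of the points with $-4\theta^2\le R\le-3\theta^2$ on those lines parallel to $e_2$ which meet $Z$.

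On such a line put $N=R_0(x'')+2\theta^2$, so that $0\le N\le4\theta^2+q\theta^2/2$. Points of $Z$ satisfy $qx_2^2/2\in[N-4\theta^2,N]$, while $Z'$ is given by $qx_2^2/2\in[N+\theta^2,N+2\theta^2]$. The function
$$
z\mapsto\frac{\sqrt z-\sqrt{(z-4)_+}}{\sqrt{z+2}-\sqrt{z+1}}
$$
is bounded on $[0,\infty)$. Comparing lengths on each line therefore gives $|Z'|\ge c|Z|$ with an absolute constant $c$.

On $Z'$ we have $3\theta^2\le y^2\le8\theta^2$, $x_2^2\le13\theta^2$ and $|x''|<\theta$. So $|(y,x')|<1/2$, and the integrand in (3.4) is at least $c_n$ there. It is nonnegative elsewhere, which completes the proof. ∎

**Lemma 3.3.** *Suppose that $-\Lambda\le\operatorname{tr}Q\le0$ and that the largest eigenvalue of $Q$ is at least $\kappa>0$. If $|w-P_Q|\le\beta$ in $B_1$, then*
$$
Q^\circ:\mathcal K(\{w>0\})\ge c|Q|-C_n\beta,\qquad c=c(n,\Lambda/\kappa)>0 .
$$

*Proof.* We have $Q^\circ:K=\omega P_{Q^\circ}$, where $\omega=-2\eta'/|x|$ is bounded and positive in $B_1$. Since $\operatorname{tr}Q\le0$, also $P_{Q^\circ}\ge P_Q$. The left side is therefore at least $\int\omega(P_Q)_+-\beta\int\omega$.

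The trace bound implies that the largest eigenvalue of $Q/|Q|$ is bounded below by a positive constant depending only on $n$ and $\Lambda/\kappa$. By compactness, $\int\omega(P_Q)_+\ge c|Q|$. ∎

We shall also use an elementary inequality. Suppose that $v\in C^1$ and $|\partial_ev|\ge m>0$ on a cube $W$ of side $\ell$ with an edge parallel to $e$. Then
$$
\int_W(|\varphi|-|v|)_+\le\frac{2\ell}{m}\int_W\Big(|\nabla\varphi|^2+\frac{\varphi^2}{\ell^2}\Big)\qquad\text{for }\varphi\in H^1(W). \tag{3.5}
$$
Indeed, on a segment $I$ parallel to $e$ the left integral is at most $m^{-1}\sup_I\varphi^2$, and $\sup_I\varphi^2\le2\ell^{-1}\int_I\varphi^2+\ell\int_I|\partial_e\varphi|^2$.

**Proposition 3.4.** *Let $H$ be an invertible indefinite symmetric matrix, and let $3\kappa$ be the smallest modulus of its eigenvalues. There are $\delta,C>0$, depending only on $H$, with the following property. Suppose that $v(0)=0$, $\nabla v(0)=0$ and*
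$$
-\Delta v=a+b\chi_{\{v>0\}}+g\quad\text{in }B_2,
$$
*where $a,b$ are constants and*
$$
|a+\operatorname{tr}H|\le\delta,\qquad 0<b\le\delta,\qquad |g(x)|\le\delta|x|^{1/2},\qquad |v-P_H|\le\delta .
$$

*(i) For $0<r\le1$, the matrix $Q_v(r)$ has the signature of $H$, and its eigenvalues have modulus greater than $\kappa$. Moreover, $\nabla v\ne0$ in $B_1\setminus\{0\}$.*

*(ii) If $\Delta v\le0$ near $0$, then $|Q_v(r)|$ is comparable to $\ln(1/r)$ as $r\to0$. The origin is a boundary point of $\{v>0\}$, and this set is not a Lipschitz domain near $0$.*

*(iii) If $n\ge3$, then $\int_{B_{1/2}}(|\varphi|-|v|)_+\le C\int_{\mathbb R^n}|\nabla\varphi|^2$ for all $\varphi\in H^1(\mathbb R^n)$.*

*Proof.* Write $Q=Q_v(r)$ and $r=e^{-s}$. Lemma 3.1, applied to $v-P_H$ and to $v$, gives
$$
\|v_r-P_Q\|_{C^1(\overline{B_1})}\le C_n\delta,\qquad
\Big|\frac{dQ}{ds}-b\,\mathcal K(\{v_r>0\})\Big|\le C_n\delta e^{-s/2}. \tag{3.6}
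$$

(i) Since $|Q_v(1)-H|\le C_n\delta$, all eigenvalues have modulus greater than $2\kappa$ at $s=0$. Each ordered eigenvalue $p(s)$ is locally Lipschitz. For almost every $s$, its derivative equals $e\cdot(dQ/ds)e$ for some corresponding unit eigenvector $e$ [13, Ch. II, §5].

Suppose that $s_1$ is the first time at which some eigenvalue $p$ has modulus $\kappa$. Before that time Lemma 3.2 applies whenever $|p|\le2\kappa$, and (3.6) gives
$$
\frac{d|p|}{ds}\ge-C_n\delta e^{-s/2}.
$$
For small $\delta$ the integral of the right side over $(0,\infty)$ exceeds $-\kappa$. So $|p|$ cannot fall from $2\kappa$ to $\kappa$, a contradiction. Taking $r=|x|$ in (3.6) now gives $|\nabla v(x)|\ge\kappa|x|/2$.

(ii) For large $s$ the trace of $Q$ is bounded and nonpositive, and $Q^\circ\ne0$ because $Q$ is indefinite. By Lemma 3.3 and (3.6), for small $\delta$,
$$
\frac{d|Q^\circ|}{ds}\ge\frac{cb}{2}-C_n\delta e^{-s/2}.
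$$
Since $dQ/ds$ is bounded, $|Q|$ is comparable to $s$.

Along a sequence $r\to0$, the functions $v_r/|Q|$ therefore converge uniformly on $B_1$ to a nonzero harmonic quadratic form $P$. It changes sign, so $0\in\partial\{v>0\}$. If $\{v>0\}$ were a Lipschitz epigraph near $0$, there would be an open cone $\mathcal C$ with $P\ge0$ on $\mathcal C$ and $P\le0$ on $-\mathcal C$. As $P$ is even, it would vanish identically.

(iii) Let $0<|z|\le1/2$ and $r=2|z|$. Choose a unit eigenvector $e$ of $Q$ with $|e\cdot z|\ge|z|/\sqrt n$. Let $W_z$ be a cube with centre $z$, side $r/(4n)$ and an edge parallel to $e$. It lies in $\{r/4<|x|<r\}$, and on it
$$
|\partial_ev|\ge\frac{\kappa r}{4\sqrt n}-C_n\delta r\ge\frac{\kappa r}{8\sqrt n}.
$$
Each dyadic shell is covered by at most $C_n$ such cubes. Summing (3.5) gives
$$
\int_{B_{1/2}}(|\varphi|-|v|)_+\le C\int_{B_1}\Big(|\nabla\varphi|^2+\frac{\varphi^2}{|x|^2}\Big).
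$$
Hardy's inequality, valid for $n\ge3$, finishes the proof. ∎

The next lemma produces solutions whose interface passes through a critical point.

**Lemma 3.5.** *Let $G$ be a bounded domain and $\mathcal M=\{\sigma\in L^2(G):0\le\sigma\le1\}$. Let $f\in C^2(G)$ have a nondegenerate critical point $x_0$, and fix a sufficiently small closed ball $B$ centred there. Let $\sigma\mapsto u_\sigma$ take weakly convergent sequences in $\mathcal M$ to sequences converging to the corresponding limit in $C(\overline G)\cap C^1(B)$. Assume that*
$$
\beta=\sup_{\sigma\in\mathcal M}\|\nabla u_\sigma-\nabla f\|_{L^\infty(B)}
$$
*is sufficiently small in terms of $f$ and $B$.*

*Then, for any continuous $F_\pm:\mathbb R\to[0,1]$, there are $\sigma\in\mathcal M$ and $\xi\in B$ with $\nabla u_\sigma(\xi)=0$ and $|\xi-x_0|\le C\beta$ such that, for $t=u_\sigma(\xi)$,*
$$
\sigma=F_+(u_\sigma)\ \text{ on }\{u_\sigma>t\},\qquad \sigma=F_-(u_\sigma)\ \text{ on }\{u_\sigma<t\}.
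$$
*On $\{u_\sigma=t\}$, the function $\sigma$ lies between $F_-(t)$ and $F_+(t)$.*

*Proof.* Let $H=\nabla^2f(x_0)$, and take $B$ so small that $|\xi-x_0-H^{-1}\nabla f(\xi)|\le\frac12|\xi-x_0|$ on $B$. Put $\vartheta_j=\min\{1,j(u_\sigma-u_\sigma(\xi))_+\}$. For small $\beta$, the map
$$
(\sigma,\xi)\mapsto\big(\vartheta_jF_+(u_\sigma)+(1-\vartheta_j)F_-(u_\sigma),\ \ \xi-H^{-1}\nabla u_\sigma(\xi)\big)
$$
sends $\mathcal M\times B$ into itself. It is continuous and compact in $L^2(G)\times\mathbb R^n$. By Schauder's theorem it has a fixed point $(\sigma_j,\xi_j)$, and $|\xi_j-x_0|\le2|H^{-1}|\beta$.

Along a subsequence, $\sigma_j\rightharpoonup\sigma$ and $\xi_j\to\xi$. The convergence $u_{\sigma_j}\to u_\sigma$ in $C(\overline G)\cap C^1(B)$ gives the assertions. ∎

Our last lemma is a sufficient condition for global optimality. Let $\lambda_2(D)$ be the second Dirichlet eigenvalue for the density $\rho_D$.

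**Lemma 3.6.** *Let $n\ge3$, let $u>0$ solve (2.1) with $t>0$, and put $D=\{u>t\}$. Suppose that*
$$
\int_\Omega(|\varphi|-|u-t|)_+\le C_*\int_\Omega|\nabla\varphi|^2\qquad\text{for all }\varphi\in H^1_0(\Omega), \tag{3.7}
$$
*and that, with $C_n$ the Sobolev constant,*
$$
\lambda\varepsilon\big(2tC_*+C_n|\Omega\setminus D|^{2/n}\big)<1-\lambda/\lambda_2(D). \tag{3.8}
$$
*Then $D$ is the unique optimal set of volume $|D|$.*

*Proof.* Since $u>0$, we have $\lambda=\lambda(D)$. Suppose that $|E|=|D|$ and $\lambda(E)\le\lambda$. Normalize the positive eigenfunction of $E$ as $w=u+\varphi$ with $\int\rho_Du\varphi=0$. Then
$$
\Big(1-\frac{\lambda}{\lambda_2(D)}\Big)\int|\nabla\varphi|^2\le\int\big(|\nabla w|^2-\lambda\rho_Dw^2\big)\le\lambda\varepsilon\int(\chi_E-\chi_D)(w^2-t^2).
$$
On $E\setminus D$ we have $w^2-t^2\le2t(|\varphi|-|u-t|)_++\varphi^2$. On $D\setminus E$ we have $t^2-w^2\le2t(|\varphi|-|u-t|)_+$. Moreover,
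$$
\int_{\Omega\setminus D}\varphi^2\le C_n|\Omega\setminus D|^{2/n}\int|\nabla\varphi|^2 .
$$
So (3.7) and (3.8) force $\varphi=0$. The two equations then give $\lambda(E)\rho_E=\lambda\rho_D$. Integrating yields $\lambda(E)=\lambda$, and hence $E=D$. ∎

## 4. Proof of Theorem 2.1: a conical point at low contrast

Normalize $\|u_0\|_{L^2}=1$. Let $\lambda_0$ be its eigenvalue, $t_0=u_0(x_0)$ and $H=\nabla^2u_0(x_0)$. The proof has four steps.

**Step 1: A solution with a critical point on the interface.** For $0\le\sigma\le1$, let $u_\sigma$ be the positive, $L^2$-normalized first eigenfunction for the density $1+\varepsilon\sigma$. For $\varepsilon\le1$ these functions are bounded in $H_0^1(\Omega)$, in some $C^{0,\alpha}(\overline\Omega)$, and in every $W^{2,p}_{\rm loc}(\Omega)$.

A normalized nonnegative eigenfunction is unique. By compactness, $\sigma\mapsto u_\sigma$ therefore has the continuity required in Lemma 3.5. Likewise $u_\sigma\to u_0$ in $C(\overline\Omega)\cap C^1_{\rm loc}(\Omega)$ as $\varepsilon\to0$, uniformly in $\sigma$.

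Apply Lemma 3.5 with $f=u_0$, $F_+=1$ and $F_-=0$. The level sets of $u_\sigma$ are null because $\Delta u_\sigma<0$. We obtain a positive solution $u$ of (2.1) and a point $\xi$ with $u(\xi)=t$ and $\nabla u(\xi)=0$. As $\varepsilon\to0$, we have $(\lambda,t,\xi)\to(\lambda_0,t_0,x_0)$. Put $D=\{u>t\}$ and $A=|D|$.

**Step 2: Structure near $\xi$.** Let $v(x)=r_0^{-2}(u(\xi+r_0x)-t)$. It satisfies the equation of Proposition 3.4 with
$$
a=\lambda t,\qquad b=\lambda\varepsilon t,\qquad g(x)=\big(\lambda\rho_D(u-t)\big)(\xi+r_0x).
$$
Here $|g(x)|\le Cr_0|x|$. As $\varepsilon\to0$, we have $a\to-\operatorname{tr}H$ and $b\to0$. Also $v$ converges uniformly on $B_2$ to $r_0^{-2}(u_0(x_0+r_0x)-t_0)=P_H+O(r_0)$.

Fix $r_0$ small, and then take $\varepsilon$ small. Proposition 3.4 applies. With (3.6), it gives assertion (iii) and the stated behaviour of $D$ near $\xi$. In particular $0<A<|\Omega|$.

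**Step 3: The inequality (3.7).** By (H), the compact set $\{u_0=t_0\}\setminus B_{r_0/4}(x_0)$ is covered by finitely many open cubes, compactly contained in $\Omega$, on each of which $|\partial_eu_0|\ge2m>0$ for an edge direction $e$. Outside these cubes and $B_{r_0/4}(x_0)$ we have $|u_0-t_0|\ge2c>0$.

For small $\varepsilon$, the same bounds hold for $u$ and $t$ with $m,c$ in place of $2m,2c$, and $B_{r_0/4}(x_0)\subset B_{r_0/2}(\xi)$. Together with Proposition 3.4(i), this shows that $S=\{\xi\}$.

Now use Proposition 3.4(iii) on $B_{r_0/2}(\xi)$, inequality (3.5) on the cubes, and $(|\varphi|-c)_+\le\varphi^2/(4c)$ elsewhere. Poincaré's inequality gives (3.7), with $C_*$ independent of $\varepsilon$.

**Step 4: Optimality.** As $\varepsilon\to0$, the left side of (3.8) tends to zero. The right side has a positive limit, because $\lambda_0$ is simple. Lemma 3.6 gives assertion (i) and completes the proof. ∎

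## 5. Proof of Theorem 2.2: further singular minimizers

### 5.1. Arbitrary contrast

Fix $\varepsilon>0$. This time we make $t$ and $|\Omega\setminus D|$ small in (3.8).

**Step 1: A nodal set with one saddle.** We construct a bounded domain $G$ with second Dirichlet eigenvalue $\mu_2>1$, and a solution of $\Delta f+f=0$ near $\overline G$. It will satisfy $f<0$ on $\partial G$, and its zero set will contain exactly one critical point $x_0$, a nondegenerate saddle.

Let $J$ be the regular radial solution, with first zero $j$, normalized by $J'(j)=-1$. Choose $R>j$ so close to $j$ that $J<0$ on $(j,R]$ and the second eigenvalue of $B_R$ exceeds $1$. Let $\Phi$ be a real radial solution in $\mathbb R^n\setminus\{0\}$ with $\Phi\sim|x|^{2-n}$ at $0$. Put
$$
y=(j-d)e_n,\qquad f(x)=J(|x|)-c\,d^{\,n-1}\Phi(x-y).
$$
As $d\to0$,
$$
d^{-1}f(y+dX)\longrightarrow 1-X_n-c|X|^{2-n}\quad\text{in }C^2_{\rm loc}(\mathbb R^n\setminus\{0\}).
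$$
The limit has exactly one critical point, $\zeta e_n$, where $\zeta^{n-1}=(n-2)c$. It is a nondegenerate saddle with value $1-\frac{n-1}{n-2}\zeta$. This value changes sign at some $c=c_*>0$. For small $d$ we can thus choose $c$ near $c_*$ so that the corresponding saddle of $f$ has value zero.

Fix $L$ large, and take $d$ small. Then $f<0$ for $0<|x-y|\le d/L$. For $|x-y|\ge Ld$ in $\overline{B_R}$, the second term of $f$ is $O(d)$ and its gradient is $O(L^{1-n})$. Zeros of $f$ in this region therefore lie near $|x|=j$ and are regular. In the intermediate region, the $C^2$ convergence excludes other critical points. Hence $G=B_R\setminus\overline{B_{d/L}(y)}$ has the required properties.

**Step 2: The optimal design.** Put $\lambda=1/(1+\varepsilon)$ and $h(x)=\cos((x-x_0)\cdot e_1)$. Let $\Psi$ be a real fundamental solution of $\Delta+1$. For small $\tau>0$ apply Lemma 3.5 to
$$
u_\sigma=f+\tau(h+2\Psi*\sigma).
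$$
Take $F_+=0$, and take $F_-$ with $F_-(z)=(1-\lambda)z_+/(2\tau)$ for $z\le2\tau$ and $F_-(z)=0$ for $z\ge3\tau$.

The resulting $u$ satisfies $\|u-f\|_{C^1(\overline G)}=O(\tau)$, and $\xi-x_0=O(\tau)$. The function $\sigma$ vanishes outside $\{|f|\le C\tau\}$, whose measure tends to zero. Thus $\Psi*\sigma\to0$ uniformly, and $t=u(\xi)=\tau(1+o(1))$.

On $\{u=t\}$ we have $-\Delta u=t-2\tau\sigma\ge\lambda t>0$, so this set is null. Consequently
$$
-\Delta u=u-(1-\lambda)u\chi_{\{0<u<t\}}=\lambda t+\lambda\varepsilon t\chi_{\{u>t\}}+g,\qquad |g|\le|u-t|.
$$
Steps 2 and 3 of Section 4 now apply in $G$, with $(f,0)$ in place of $(u_0,t_0)$ and with $\tau\to0$. They give the local structure at $\xi$ and (3.7) with $C_*$ independent of $\tau$. They also show that $\xi$ is the only critical point of $u$ in a fixed neighbourhood of $\{f=0\}$.

Hence $\Omega=\{u>0\}\Subset G$ has $C^2$ boundary, and $u$ solves (2.1) there. By monotonicity of eigenvalues, $\lambda_2(D)\ge\lambda\mu_2>\lambda$. In particular $\Omega$ is connected, since each component carries an eigenfunction with eigenvalue $\lambda$. Finally $t\to0$ and $|\Omega\setminus D|\to0$, so (3.8) holds for small $\tau$. This proves (a). ∎

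### 5.2. A singular sphere

Let $G\subset\mathbb R^3$ be a smooth domain satisfying (H), and for large $L$ set
$$
\Omega=\{(y,z)\in\mathbb R^2\times\mathbb R^{n-2}:\ (y,|z|-L)\in G\}.
$$
On functions invariant under rotations of $z$, the Laplacian becomes $\Delta+\frac{n-3}{L+x_3}\partial_3$ on $G$. As $L\to\infty$, its first eigenfunction converges in $C^2(\overline G)$ to that of $G$. Fix $L$ so large that it satisfies (H) as a function on $G$.

Carry out Steps 1–3 of Section 4 on $G$, using invariant densities. We have $\nabla u(\xi)=0$, and $u$ is locally bounded in $C^{1,1/2}$ uniformly in $\varepsilon$. The first-order term therefore contributes $O((r_0|x|)^{1/2})$ to $g$, which Proposition 3.4 allows. Since $a>0$, also $\Delta v\le0$ near $0$.

We obtain (3.7) on $G$. Apply it on each meridian section and integrate over $z/|z|$. This gives (3.7) on $\Omega$ for all $\varphi$, invariant or not. For small $\varepsilon$, Lemma 3.6 shows that $D$ is the unique optimal set. Its singular set is the orbit of $\xi$, which proves (b). ∎

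### 5.3. The unstable obstacle problem

Let $H=\operatorname{diag}(1,\dots,1,1-n)$. Apply Lemma 3.5 in $B_3$ to $u_\sigma=P_H+b(-\Delta)^{-1}\sigma$, using the Dirichlet inverse, with $F_+=1$ and $F_-=0$. Since $\Delta u=0$ almost everywhere on $\{u=t\}$, we get $\sigma=\chi_{\{u>t\}}$.

For small $b$, Proposition 3.4 applies to $w=u(\xi+\cdot)-t$ with $a=0$ and $g=0$. Let $I(w)=\int_{B_{1/2}}(|\nabla w|^2-2bw_+)$. For $\varphi\in H_0^1(B_{1/2})$,
$$
\begin{aligned}
I(w+\varphi)-I(w)&=\int|\nabla\varphi|^2-2b\int\big[(w+\varphi)_+-w_+-\varphi\chi_{\{w>0\}}\big]\\
&\ge\int|\nabla\varphi|^2-2b\int(|\varphi|-|w|)_+\ \ge\ (1-2Cb)\int|\nabla\varphi|^2 .
\end{aligned}
$$
For small $b$, the function $v=w/b$ proves (c). ∎

## 6. Proof of Theorem 2.3: absence of edges

Let $D=\{u>t\}$ be optimal. After a dilation, we may assume that $S$ has distance greater than $3$ from $\partial\Omega$.

**Step 1: A consequence of optimality.** Let $Z\subset\Omega$ be compact with $\mathcal H^{n-2}(Z)<\infty$. We claim that for every $\gamma>0$ there is a neighbourhood $U$ of $Z$ such that
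$$
|U\cap\{|u-t|<h\}|\le\gamma h\qquad\text{for all small }h>0. \tag{6.1}
$$

The set $\Omega\setminus Z$ is connected and $\{u=t\}$ has empty interior. So $u-t$ takes both signs in some ball $B'\Subset\Omega\setminus Z$. Since $u$ is Lipschitz there, integration along parallel segments gives
$$
|B'\cap\{0<\pm(u-t)<h\}|\ge c_0h\qquad\text{for small }h.
$$
Sets of finite $\mathcal H^{n-2}$ measure have zero capacity [12, §4.7]; for $n=2$ one uses logarithmic cutoffs. Thus there is $\psi\in H_0^1(\Omega)$ with arbitrarily small $\int|\nabla\psi|^2$, equal to $1$ on a neighbourhood $U$ of $Z$ and to $0$ on $B'$.

Take sets $F\subset U\cap\{t-h<u<t\}$ and $F'\subset B'\cap\{t<u<t+h\}$ of equal measure $m$. Put $E=(D\setminus F')\cup F$ and $w=u+3h\psi$. Then $w>t+2h$ on $F$ and $w<t+h$ on $F'$. Since $\lambda(E)\ge\lambda$,
$$
\lambda\varepsilon\,thm\le\lambda\varepsilon\int(\chi_E-\chi_D)w^2\le\int\big(|\nabla w|^2-\lambda\rho_Dw^2\big)\le9h^2\int|\nabla\psi|^2 .
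$$
We may take $m$ to be the smaller of $c_0h$ and $|U\cap\{t-h<u<t\}|$. If $\int|\nabla\psi|^2$ is small enough, the latter measure is therefore at most $\gamma h/2$. The opposite exchange, with $w=u-3h\psi$ and $h<t/3$, treats $U\cap\{t<u<t+h\}$. This proves (6.1).

**Step 2: Two kinds of singular points.** For $x\in S$ put $v=u(x+\cdot)-t$, $Q=Q_v(r)$ and $M(x,r)=|Q^\circ|$. The trace of $Q$ is bounded and nonpositive. By Lemma 3.1, uniformly in $x$ and $r\le1/2$,
$$
\|v_r-P_{Q^\circ}\|_{C^1(\overline{B_1})}\le C,\qquad M(x,r)\le C\ln(1/r). \tag{6.2}
$$
A traceless symmetric matrix of norm $1$ has an eigenvalue at least $1/n$ and another at most $-1/n$. For large $M$, Lemma 3.3 and (3.2) therefore give
$$
\frac{dM}{ds}\ge\lambda\varepsilon t\Big(c-\frac CM\Big)-Ce^{-s}.
$$
Fix $M_0$ large and $r_0$ small. If $M(x,r)\ge M_0$ for one $r\le r_0$, the same holds for all smaller $r$. Hence $S$ is the union of the closed sets
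$$
S_0=\{x\in S:M(x,r)\le M_0\text{ for all }r\le r_0\},
$$
$$
S_j=\{x\in S:M(x,r)\ge M_0\text{ for all }r\le r_0/j\},\qquad j\ge1 .
$$

**Step 3: The contradiction.** Suppose that $\mathcal H^{n-2}(S)>0$. A closed set of positive Hausdorff measure contains a compact subset of positive finite measure [14, Ch. 8]. So some $S_j$ contains a compact set $Z$ with $0<\mathcal H^{n-2}(Z)<\infty$. For all small $r$, a maximal $2r$-separated subset of $Z$ has at least $cr^{2-n}$ points. Let $U$ be any neighbourhood of $Z$.

*Case one: $j=0$.* By (6.2), $|u-t|<Cr^2$ on $B_r(x)$ for $x\in Z$. Taking $h=Cr^2$ gives $|U\cap\{|u-t|<h\}|\ge c'h$ for small $h$, with $c'$ independent of $U$. This contradicts (6.1).

*Case two: $j\ge1$.* Let $x\in Z$, let $r$ be small, and put $N=P_{Q^\circ}/M$. In the plane of the two extreme eigenvectors there is a point $y$ with $|y|=1/2$, $N(y)=0$ and $|\nabla N(y)|\ge1/(2n)$. Let $\nu$ be the direction of $\nabla N(y)$ and $\theta=1/(8n)$.

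By (6.2), $v_r/M$ is within $C/M_0$ of $N$ in $C^1$. For large $M_0$ it follows that $\partial_\nu v_r/M\ge1/(4n)$ on $B_\theta(y)$. It also follows that $v_r$ has a zero in $B_{\theta/4}(y)$ on every line parallel to $\nu$ passing within distance $c_n$ of $y$. Since $|\nabla v_r|\le C\ln(1/r)$,
$$
\big|B_{\theta r/2}(x+ry)\cap\{|u-t|<h\}\big|\ge\frac{c\,h\,r^{n-2}}{\ln(1/r)}\qquad\text{for }h\le r^2. \tag{6.3}
$$

The ball $B_{\theta r}(x+ry)$ contains no critical point of $u$. Points of the ball in (6.3) therefore have distance from $Z$ in $[\theta r/2,r)$. Take $r_k=(\theta/2)^k$, and for each $k$ let $x$ run through a maximal $2r_k$-separated subset of $Z$. The resulting balls are pairwise disjoint, and they lie in $U$ for $k\ge k_0$. Summing (6.3) gives
$$
\frac{|U\cap\{|u-t|<h\}|}{h}\ge c\sum_{k\ge k_0,\ r_k^2\ge h}\frac1k\longrightarrow\infty\qquad\text{as }h\to0 .
$$
This again contradicts (6.1). ∎

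## 7. Appendix: genericity of hypothesis (H)

We topologize smooth domains by $C^\infty$ perturbations of the boundary. Results of the following kind go back to Uhlenbeck [17]; we include a direct proof.

**Proposition 7.1.** *Let $n\ge2$. For an open dense set of bounded connected smooth domains, $u_0$ is a Morse function with distinct critical values. Every such domain that is not contractible satisfies (H).*

*Proof.* Openness follows from the continuous dependence of $u_0$ on the domain in $C^2$ and from Hopf's lemma.

For density we may assume that $\partial\Omega$ is analytic. Then $u_0$ extends across $\partial\Omega$ as a solution of $\Delta u_0+k^2u_0=0$, with $\nabla u_0\ne0$ on $\partial\Omega$. If $h$ is a small real entire solution, $u_0+h$ is positive in a nearby smooth domain and vanishes on its boundary. It is therefore the first eigenfunction of that domain.

Take $h=\sum_i(\alpha_i\cos kx_i+\beta_i\sin kx_i)$. The map $(x,\alpha,\beta)\mapsto\nabla(u_0+h)(x)$ is a submersion. By Sard's theorem, $u_0+h$ is Morse for almost every $(\alpha,\beta)$.

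Next add $\tau\sin(k\,\theta\cdot x+\gamma)$ with $|\theta|=1$. For generic $\theta$ and $\gamma$, this sine takes distinct values at the finitely many critical points. These values are the derivatives of the critical values at $\tau=0$. So the critical values are distinct for small $\tau\ne0$.

Finally, $u_0$ has no interior local minimum, since $\Delta u_0<0$. If all critical points were maxima, their basins under the gradient flow would partition $\Omega$ into open sets homeomorphic to $\mathbb R^n$. Being connected, $\Omega$ would be contractible. Hence there is a saddle, and (H) holds. ∎

## 8. Concluding remarks

The planar regularity theorem for composite membranes does not extend to any higher dimension. The nondegeneracy and growth statements in Proposition 3.4 also hold for $n=2$. What fails there is Hardy's inequality, and with it minimality.

Three questions are not settled here. First, our results place the largest possible dimension of $S$ between $n-3$ and $n-2$; we expect the answer to be $n-3$. Second, the volume in our examples is tuned to a change of topology, and we do not know whether optimal interfaces are smooth for almost every volume. Third, none of our domains is convex, and regularity in convex domains remains open.
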